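# A Schilder theorem for strong convergence: large deviations for polynomials in random and deterministic matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large deviation principle at speed $N$, jointly for the extreme eigenvalues and spectra of all self-adjoint polynomials in independent GOE or GUE matrices, Haar matrices, and deterministic matrices that may have outliers. The rate function is the least energy of an adapted Hilbert–Schmidt drift added to a free Brownian motion on a Fock space. For a GOE or GUE matrix plus a deterministic matrix with any number of outliers, we solve this variational problem. This proves a conjecture of Boursier and Guionnet.

## 1. Introduction

### 1.1 Previous results

The typical spectrum of a polynomial in random and deterministic matrices is described by the strong convergence theorems [HT, Mal, CM] and their extensions to outliers [CDFF, BBC]. Large deviation principles (LDPs) are known in two separate settings.

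*One random and one deterministic matrix.* After the GOE itself [BDG], LDPs for extreme eigenvalues were proved for rank-one deformations [Mai], finite-rank deformations [GH], and full-rank deformations without outliers [Mc]. The sum $A+UBU^*$ was treated in [GM], with restrictions on the outliers. Boursier and Guionnet [BG] obtained the LDP for a full-rank deformation with one outlier. Their result includes the deviations that push the outlier towards the bulk, which tilting by spherical integrals does not reach. They conjectured a joint LDP for several outliers [BG, Conjecture 1].

*Several random matrices and no deterministic ones.* Austin [Au] proved an LDP for tuples of Haar unitaries that covers the norms of all polynomials. Guionnet, Husson and Reker treated Gaussian Kronecker matrices [GHR1] and then polynomials in GOE or GUE matrices [GHR2]. They obtain the LDP for the largest eigenvalue, and the rate of the event that the spectrum meets a given set. They leave open the probability that several norms are simultaneously close to prescribed values. They also remark that including deterministic matrices in Austin's theorem "seems quite a non-trivial extension".

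We prove one theorem that covers both settings. It allows any finite number of Gaussian, Haar and deterministic matrices, with arbitrary outliers. It is a joint LDP for all polynomials, and it describes the destruction of outliers as well as their creation.

### 1.2 Setting

Fix $\beta\in\{1,2\}$. Let $\mathbb K=\mathbb R$ if $\beta=1$ and $\mathbb K=\mathbb C$ if $\beta=2$. Matrices and Hilbert spaces are over $\mathbb K$. Let $G^N=(G_1^N,\dots,G_d^N)$ be independent self-adjoint $N\times N$ matrices with density proportional to $\exp(-\beta N\operatorname{Tr}G^2/4)$. The size $N$ may range over any infinite set of integers.

We write $\operatorname{tr}$ for the normalized trace, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_2$ for the unnormalized Hilbert–Schmidt norm. For tuples, $\|x\|=\max_j\|x_j\|$ and $\|x\|_2^2=\sum_j\|x_j\|_2^2$. A *polynomial* is a noncommutative $*$-polynomial over $\mathbb K$. A *matrix polynomial* has coefficients in some $M_L(\mathbb C)$. Evaluated at operators on $\mathcal H$, it acts on $\mathbb C^L\otimes_{\mathbb K}\mathcal H$.

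For a bounded self-adjoint operator $X$, set
$$\lambda_k(X)=\sup_{\dim V=k}\ \min_{\xi\in V,\ \|\xi\|=1}\langle\xi,X\xi\rangle .$$
For a matrix this is the $k$-th largest eigenvalue. If $k$ exceeds the dimension, we let $\lambda_k$ be the smallest eigenvalue. In infinite dimension, $\lambda_\infty(X)=\lim_k\lambda_k(X)$ is the top of the essential spectrum.

The **type** of a finite tuple $x$ of bounded operators is
$$\Lambda(x)=\big(\lambda_k(P(x))\big)_{k\ge1,\ P},$$
where $P$ runs over all self-adjoint matrix polynomials. Let $\mathfrak T$ be the space of types of tuples of a given length, with the topology of pointwise convergence. Polynomials with coefficients over $\mathbb Q(i)$ define the same topology, and $\mathfrak T$ is Polish (Section 2). It plays the role of the Abért–Elek space used in [Au].

Extreme eigenvalues and norms are continuous functions of the type. So is the spectrum of a self-adjoint $P(x)$ in the Hausdorff metric, because
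$$\operatorname{dist}(c,\operatorname{sp}P(x))^2=-\lambda_1\big(-(P(x)-c)^2\big)\qquad(c\in\mathbb R).$$

Let $A^N$ be a tuple of deterministic $N\times N$ matrices. Our only hypothesis is the following.

**(H)** *Every coordinate of $\Lambda(A^N)$ converges, and $\operatorname{tr}Q(A^N)$ has a limit $\tau(Q)$ for every polynomial $Q$.*

Every bounded sequence satisfies (H) along a subsequence. Strongly convergent families satisfy it, and it is preserved by adding finite-rank spikes with convergent overlaps (Remark 2.3). Under (H) there is a tuple $a$ on a separable infinite-dimensional space $\mathcal H$ with $\Lambda(a)=\lim\Lambda(A^N)$; see Section 2. Fix any such $a$. It retains the outliers of $A^N$, which $\tau$ does not see.

### 1.3 The main theorem

Let $L^2(\tau)$ be the GNS space of $\tau$, with cyclic vector $\hat1$ and GNS tuple $a^\tau$. For a real Hilbert space $\mathfrak h$, define
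$$\mathcal F(\mathfrak h)=\bigoplus_{p\ge0}\big(\mathfrak h\otimes L^2(\tau)\big)^{\otimes p}\otimes\mathcal H. \tag{1.1}$$
Let $\tilde a$ act as $a$ on the summand $p=0$, and as $1\otimes a^\tau$ on the first tensor factor when $p\ge1$. For $w\in\mathfrak h$, put
$$\ell(w)\zeta=(w\otimes\hat1)\otimes\zeta,\qquad s(w)=\ell(w)+\ell(w)^*.$$

Let $\mathcal F_t=\mathcal F(L^2([0,t];\mathbb R^d))\subset\mathcal F_1$, and let $s_j=s(1_{[0,1]}e_j)$. Thus $s=(s_1,\dots,s_d)$ is a free Brownian motion at time $1$.

A **control** is a measurable family $(\kappa_t)_{0\le t\le1}$ of $d$-tuples of self-adjoint Hilbert–Schmidt operators on $\mathcal F_1$, such that $\kappa_t$ vanishes on $\mathcal F_t^\perp$ and the energy below is finite. Its energy and outcome are
$$\mathcal E(\kappa)=\frac\beta4\int_0^1\|\kappa_t\|_2^2\,dt,\qquad \Phi(\kappa)=\Lambda\Big(\tilde a,\ s+\int_0^1\kappa_t\,dt\Big).$$

**Theorem A.** *Under (H), $\Lambda(A^N,G^N)$ satisfies an LDP in $\mathfrak T$ at speed $N$, with good rate function*
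$$I(\vartheta)=\sup_{O\ni\vartheta\text{ open}}\ \inf\{\mathcal E(\kappa):\Phi(\kappa)\in O\}. \tag{1.2}$$
*For every continuous map $F$ from $\mathfrak T$ to a metric space, $F(\Lambda(A^N,G^N))$ satisfies an LDP whose good rate function is (1.2) with $F\circ\Phi$ in place of $\Phi$.*

In particular, the spectra, extreme eigenvalues and norms of any countable family of self-adjoint matrix polynomials satisfy a joint LDP. Even without deterministic matrices, this answers the question on several norms in [GHR2]. The theorem also applies to Gaussian sample covariance matrices, signal-plus-noise matrices and matrices with a block variance profile, all with spikes.

**Corollary B.** *Assume (H). Let $U^N$ be a tuple of independent Haar matrices, independent of $G^N$, in $SO(N)$ if $\beta=1$ and in $U(N)$ if $\beta=2$. Then $\Lambda(A^N,G^N,U^N)$ satisfies an LDP at speed $N$ with a good rate function.*

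This extends Austin's LDP for norms to deterministic matrices. It covers $A+UBU^*$ with outliers in both $A$ and $B$, in both tails. The rate function is a contraction of (1.2), described in Section 4.4.

### 1.4 The deformed GOE and GUE

Formula (1.2) is an infinite-dimensional variational problem, and we do not claim a closed form for general polynomials. We solve it for the model of [BG].

Let $B_N$ be deterministic self-adjoint matrices whose empirical spectral measures converge weakly to a probability measure $\nu$, with $\rho_0=\max\operatorname{supp}\nu<\infty$. Assume that
$$\lambda_i(B_N)\to\theta_i\in\mathbb R\quad\text{for each }i,\qquad \lim_{i\to\infty}\theta_i=\rho_0.$$
There may be infinitely many outliers, and $B_N$ need not be uniformly bounded below. For $u\ge\rho_0$, put
$$g(u)=\int\frac{d\nu(b)}{u-b},\qquad H(u)=u+g(u),\qquad T(u)=\min_{u'\ge u}H(u'),$$
where $g(\rho_0)=+\infty$ is allowed. Then $\rho_1=T(\rho_0)$ is the right edge of the free convolution of $\nu$ with the semicircle law [Bi]. Define
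$$J(\theta,x)=\frac\beta2\int_\theta^\infty\big(x-H(u)\big)_+\,du+\frac\beta2\int_{\rho_0}^\theta\big(T(u)-x\big)_+\,du. \tag{1.3}$$

**Theorem C.** *The sequence $(\lambda_i(B_N+G_1^N))_{i\ge1}$ satisfies an LDP in $\mathbb R^{\mathbb N}$ at speed $N$. Its good rate function is*
$$\mathcal J(x)=\begin{cases}\sum_{i\ge1}J(\theta_i,x_i)&\text{if }x_1\ge x_2\ge\dots\ge\rho_1,\\ +\infty&\text{otherwise.}\end{cases}$$

For $x\ge\rho_1$, convexity of $H$ lets us write $\{H\le x\}=[\omega^*(x),\omega(x)]$. Then (1.3) becomes the oriented integral
$$J(\theta,x)=\frac\beta2\int_{\theta\vee\omega^*(x)}^{\omega(x)}\big(x-H(u)\big)\,du. \tag{1.4}$$
After reflection, this is $\beta$ times the one-outlier rate function of [BG] for variance $1$. Other variances follow by scaling. Since $J(\rho_0,\rho_1)=0$, taking $\theta_i=\rho_0$ for $i>k$ and projecting onto the first $k$ coordinates **proves Conjecture 1 of [BG]**. We do not use the one-outlier theorem.

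### 1.5 Method

The Boué–Dupuis formula [BD] turns the problem into a control problem for matrix Brownian motion. Stochastic calculus and control have been used for matrices at speed $N^2$ in [BCG, Da, GJNP], with ultraproducts in [Da]. A dynamical proof of the rank-one LDP is given in [DM].

At speed $N$ the drift has bounded Hilbert–Schmidt norm, so it is close in operator norm to a drift of bounded rank. After discretizing time, the controlled process alternates two moves: adding a matrix of bounded rank, and adding an independent Gaussian matrix. We show that both moves depend asymptotically only on the current type and trace. Strategies can therefore be transferred in both directions between matrices and the Fock space.

## 2. Types and finite-rank perturbations

Fix a free ultrafilter $\mathcal U$. Let $x^N$ be uniformly bounded tuples on Hilbert spaces whose dimensions are infinite or tend to infinity. They induce a tuple $x^{\mathcal U}$ on the Hilbert space ultraproduct. Finite orthonormal families in the ultraproduct lift to orthonormal families in the factors, so
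$$\Lambda(x^{\mathcal U})=\lim_{\mathcal U}\Lambda(x^N). \tag{2.1}$$

Any tuple has the same type as its restriction to some separable reducing subspace, which may be required to contain a given countable set. To see this, include nearly optimal subspaces for the countably many $\lambda_k(P)$ that determine the type.

These two facts produce the tuple $a$ of Section 1.2. Together with compactness in each finite dimension, they show that the types of tuples of norm at most $R$ form a compact set. Hence $\mathfrak T$ is locally compact and Polish. For continuous $f:\mathfrak T\to\mathbb R$ we write $f(x)=f(\Lambda(x))$. By compactness, for all $R,\varepsilon>0$ there is $\delta>0$ such that, on every Hilbert space,
$$\|x\|,\|x'\|\le R,\quad\|x-x'\|\le\delta\quad\Longrightarrow\quad|f(x)-f(x')|\le\varepsilon. \tag{2.2}$$

Let $x$ act on an infinite-dimensional space. Say that $x$ **absorbs** $z$ if $\lambda_1(P(z))\le\lambda_\infty(P(x))$ for all self-adjoint matrix polynomials $P$. Let $n_c(X)$ be the rank of $1_{(c,\infty)}(X)$. Then $\lambda_k(X)>c$ if and only if $n_c(X)\ge k$, and $n_c$ is additive under direct sums. Therefore
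$$\Lambda(x\oplus z)=\Lambda(x)\iff x\text{ absorbs }z. \tag{2.3}$$

The next lemma is a form of Voiculescu's theorem [Vo] in Hadwin's rank formulation [Ha]. We give a proof, based on the argument for Glimm's lemma, that also covers the real case.

**Lemma 2.1.** *Let $y=x^{\mathcal U}$ be an ultraproduct as above. Let $x$ be a tuple on a separable infinite-dimensional space $\mathcal H$ with $\Lambda(x)=\Lambda(y)$. Then there is an isometry $V$ such that $VQ(x)=Q(y)V$ for all polynomials $Q$. Moreover,*
$$\Lambda(x,K)=\Lambda(y,VKV^*)$$
*for every tuple $K$ of finite-rank operators on $\mathcal H$.*

*Proof.* **The compact part.** In this step we complexify if $\mathbb K=\mathbb R$. Equality of types gives an isometric $*$-homomorphism $\pi$ on the unital algebra $C^*(x)$, with $\pi(x)=y$, which preserves every $\lambda_k$. Let $\mathcal C$ be the ideal of compact operators in $C^*(x)$, and put $\mathcal H_c=\overline{\mathcal C\mathcal H}$.

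A nondegenerate representation of an algebra of compact operators is determined by the ranks of the images of its minimal projections [Ar, §1.4]. The map $\pi$ preserves these ranks. So there is a unitary $V_0$ from $\mathcal H_c$ onto the essential space of $\pi(\mathcal C)$ that intertwines $\mathcal C$. Since $\mathcal C$ is an ideal, $V_0$ intertwines all of $C^*(x)$.

In the real case, both spaces are invariant under conjugation, and $\overline{V_0}$ is also an intertwiner. Thus $W=V_0^{\mathsf T}V_0$ is a symmetric unitary commuting with $C^*(x)$. A Borel square root $W^{1/2}$ has the same properties. The intertwiner $V_0W^{-1/2}$ is real, because its conjugate is $\overline{V_0}W^{1/2}=V_0W^{-1/2}$. We use it in place of $V_0$.

**The remaining part.** Let $Q$ be a self-adjoint polynomial. The operator $(Q(x)-\lambda_\infty(Q(x)))_+$ lies in $\mathcal C$. Hence every unit vector $\xi\perp\mathcal H_c$ satisfies
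$$\langle\xi,Q(x)\xi\rangle\le\lambda_\infty(Q(y)). \tag{2.4}$$

Let $S$ be the set of linear functionals $\varphi$ on self-adjoint polynomials that are pointwise limits of $Q\mapsto\langle\zeta_\alpha,Q(y)\zeta_\alpha\rangle$ along weakly null nets of unit vectors $\zeta_\alpha$. This set is closed.

In an ultraproduct, a diagonal choice of representatives turns approximate solutions of countably many conditions into an exact solution. So each $\varphi\in S$ is realized exactly by a unit vector orthogonal to any prescribed separable subspace. It follows that $S$ is convex: realize a second functional orthogonally to the cyclic subspace of the first, and take a weighted sum of the two vectors.

An orthonormal sequence approaching the top of the essential spectrum shows that $\sup_{\varphi\in S}\varphi(Q)\ge\lambda_\infty(Q(y))$. By (2.4) and the Hahn–Banach theorem, the functional of every unit vector $\xi\perp\mathcal H_c$ belongs to $S$. This functional determines the cyclic representation generated by $\xi$.

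Decompose $\mathcal H_c^\perp$ into countably many cyclic subspaces. Embed them one at a time, orthogonally to $V_0\mathcal H_c$ and to all earlier images. This defines $V$.

**Perturbations.** We now have $y\cong x\oplus z$, and $x$ absorbs $z$ by (2.3). Since $P(x,K)-P(x,0)$ has finite rank, $(x,K)$ absorbs $(z,0)$. Apply (2.3) again. ∎

Let $\mathcal K_r(\mathcal H)$ be the set of $d$-tuples of self-adjoint operators on $\mathcal H$, each of rank and norm at most $r$.

**Lemma 2.2 (transfer).** *Let $x^N$ and $y^N$ be uniformly bounded tuples on spaces whose dimensions are infinite or tend to infinity. Suppose the distance between their types tends to $0$. For any $K^N\in\mathcal K_r$ on the space of $x^N$, there are $K'^N\in\mathcal K_r$ on the space of $y^N$ such that the distance between $\Lambda(x^N,K^N)$ and $\Lambda(y^N,K'^N)$ tends to $0$.*

*Proof.* Otherwise, pass to a subsequence on which the infimum of this distance over $K'^N$ is at least some $\varepsilon>0$. Restrict $(x^{\mathcal U},K^{\mathcal U})$ to a separable reducing subspace that preserves its type, and call the restriction $(x,K)$. Then $\Lambda(x)=\Lambda(y^{\mathcal U})$, so Lemma 2.1 gives
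$$\Lambda(x^{\mathcal U},K^{\mathcal U})=\Lambda(y^{\mathcal U},VKV^*).$$
By lifting eigenvectors, $VKV^*$ lifts to a sequence in $\mathcal K_r$. This contradicts (2.1). ∎

**Remark 2.3.** Suppose $A^N$ satisfies (H), and $\xi_1^N,\dots,\xi_q^N$ are vectors for which all $\langle\xi_i^N,Q(A^N)\xi_j^N\rangle$ converge. Then $(A^N,K^N)$ satisfies (H), where $K^N=(\xi_i^N\xi_j^{N*})_{i,j}$.

Indeed, let $(z,K)$ be the restriction of $(A^{\mathcal U},K^{\mathcal U})$ to the reducing subspace generated by these vectors. Up to unitary equivalence it does not depend on $\mathcal U$. For $c>\lambda_\infty(P(A^{\mathcal U},0))$,
$$n_c(P(A^{\mathcal U},K^{\mathcal U}))=n_c(P(A^{\mathcal U},0))+n_c(P(z,K))-n_c(P(z,0)).$$
For $c$ below that threshold, the left side is infinite. So the limiting type does not depend on $\mathcal U$.

## 3. Adding independent Gaussian matrices

A **pair** $(x,\tau)$ consists of a tuple and a tracial state on polynomials with bounded GNS tuple $x^\tau$. Matrices always carry their normalized trace. Convergence of pairs means convergence of the types and of all values $\tau(Q)$. Fix a metric $\mathrm d$ for it.

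Call a pair on a separable infinite-dimensional space **matricial** if it is a limit of matrix tuples whose sizes tend to infinity. We have
$$(x,\tau)\text{ matricial}\quad\Longrightarrow\quad x\text{ absorbs }x^\tau. \tag{3.1}$$
Indeed, let $c>\lambda_\infty(P(x))$. Then $P$ evaluated at the approximating matrices has boundedly many eigenvalues above $c$. So $(P(x^\tau)-c)_+$ has trace zero. It therefore vanishes, because a trace is faithful in its GNS representation.

Apply construction (1.1) to $(x,\tau)$ with $\mathfrak h=\mathbb R^d$. In this section, write $\ell_j=\ell(e_j)$ and $s_j=s(e_j)$. Let $\Gamma x$ be the tuple $(\tilde x,s)$, equipped with the free product of $\tau$ and the law of $d$ free standard semicircular variables.

The following lemma follows the approach of Male and Shlyakhtenko [Mal], through the universal property of Toeplitz algebras [Pi]; see also [GK]. We include a proof because our traces need not be faithful.

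**Lemma 3.1.** *If deterministic matrices $y^N$ converge to $(y,\tau)$, then almost surely, for every matrix polynomial $P$,*
$$\limsup_N\|P(y^N,G^N)\|\le\|P(\tilde y,s)\|.$$

*Proof.* Work over $\mathbb C$. Write $G_j^N=\sum_\alpha g_{j\alpha}E_\alpha$, with independent standard real Gaussians $g_{j\alpha}$ and self-adjoint matrices $E_\alpha$. Put
$$L_j^N=\sum_\alpha E_\alpha\otimes\ell_{j\alpha},\qquad s_j^N=L_j^N+L_j^{N*},$$
where the $\ell_{j\alpha}$ are free creation operators of orthonormal vectors. For $b\in M_N(\mathbb C)$,
$$L_i^{N*}(b\otimes1)L_j^N=\delta_{ij}\big(\operatorname{tr}(b)I+1_{\beta=1}N^{-1}b^{\mathsf T}\big)\otimes1.$$
Let $\mathbf y,\mathbf L$ be the classes of $y^N\otimes1$ and $L^N$ in the $C^*$-algebra of bounded sequences modulo null sequences. The map $y\mapsto\mathbf y$ extends to a $*$-homomorphism, and
$$\mathbf L_i^*Q(\mathbf y)\mathbf L_j=\delta_{ij}\tau(Q)1. \tag{3.2}$$

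We claim that for every polynomial $R$,
$$\|R(\mathbf y,\mathbf L)\|\le\|R(\tilde y,\ell)\|. \tag{3.3}$$
Represent $(\mathbf y,\mathbf L)$ faithfully. Put $y'=\mathbf y\otimes1$ and $L'=\mathbf L\otimes S$, where $S$ is the unilateral shift. These operators still satisfy (3.2). Testing on unit vectors almost fixed by $S$ and $S^*$ gives $\|R(\mathbf y,\mathbf L)\|\le\|R(y',L')\|$.

Let $M_0$ be the space on which $(y',L')$ acts. Let $M_{p+1}$ be the closed span of the subspaces $Q(y')L_j'M_p$. These spaces decrease, and their intersection is zero because of the shift. Put $E=\mathbb R^d\otimes L^2(\tau)$. By (3.2), the map
$$\big(e_j\otimes Q(y^\tau)\hat1\big)\otimes\zeta\longmapsto Q(y')L_j'\zeta$$
is an isometry carrying $E\otimes M_p$ onto $M_{p+1}$. Hence $M_0=\bigoplus_pE^{\otimes p}\otimes\mathcal W$, where $\mathcal W=M_0\ominus M_1$. Under this identification, $(y',L')$ is construction (1.1) applied to $(y'|_{\mathcal W},\tau)$.

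Now $R(\tilde y,\ell)$ lies in the algebraic tensor product of $B(\bigoplus_pE^{\otimes p})$ and $C^*(y)$. Applying the $*$-homomorphism $y\mapsto y'|_{\mathcal W}$ to the second factor gives $R(y',L')$, and cannot increase the norm. This proves (3.3).

Next we use the following theorem [BBvH, §2.1]. Let $X=X_0+\sum_\alpha g_\alpha X_\alpha$ be a self-adjoint $D\times D$ Gaussian matrix. Let $X_{\rm free}$ be obtained by replacing the $g_\alpha$ by free semicirculars. Put $\sigma^2=\|\sum_\alpha X_\alpha^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $X$. With probability at least $1-e^{-t^2}$,
$$\operatorname{sp}X\subset\operatorname{sp}X_{\rm free}+C\big(\sqrt{v\sigma}\,(\log D)^{3/4}+vt\big)[-1,1].$$

Apply this to $X=Z(y^N,G^N)$, where $Z$ is a self-adjoint matrix polynomial of degree one. Here $\sigma=O(1)$, $v=O(N^{-1/2})$ and $D=O(N)$. Take $t=N^{1/4}$. By Borel–Cantelli and (3.3), almost surely all limit points of $\operatorname{sp}Z(y^N,G^N)$ lie in $\operatorname{sp}Z(\tilde y,s)$. By density, this holds for all $Z$ simultaneously.

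The linearization theorem [HT, §2] states that spectral inclusion for all such $Z$ yields a unital $*$-homomorphism between the generated $C^*$-algebras. Here it sends $(\tilde y,s)$ to the class of $(y^N,G^N)$ modulo null sequences. This gives the result. ∎

By adding a constant, the same bound holds for $\lambda_1$ of a self-adjoint matrix polynomial. We now recover all the $\lambda_k$.

**Proposition 3.2.** *If deterministic matrices $x^N$ converge to a matricial pair $(x,\tau)$, then $(x^N,G^N)\to\Gamma x$ in probability.*

*Proof.* Convergence of the traces is Voiculescu's asymptotic freeness [AGZ, §5.4]. Fix $P$, $k$ and $\varepsilon>0$, and write $X=P(\tilde x,s)$ and $X^N=P(x^N,G^N)$. It suffices to show that every subsequence has a further subsequence along which $\limsup|\lambda_k(X^N)-\lambda_k(X)|\le\varepsilon$ almost surely.

Let $(\xi_l)$ be an orthonormal basis of the space of $x$. By induction on tensor length, the vectors
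$$\zeta=\sum_{l\le q}Q_l(\tilde x,s)\xi_l, \tag{3.4}$$
where the $Q_l$ are columns of complex polynomials, are dense in the space of $X$. Choose two finite families of such vectors:

1. orthonormal $\zeta_1,\dots,\zeta_k$ such that the compression of $X$ to their span is at least $\lambda_k(X)-\varepsilon$;
2. $\eta_1,\dots,\eta_{k-1}$ such that $X-\sum_i\eta_i\eta_i^*\le\lambda_k(X)+\varepsilon$.

The second family exists because $(X-\lambda_k(X))_+$ has rank at most $k-1$. Take $q$ large enough for both families, and put $e_{lm}=\xi_l\xi_m^*$ for $l,m\le q$.

By Lemma 2.1 and (2.1), along a further subsequence there are orthonormal $\xi_1^N,\dots,\xi_q^N$ with $\Lambda(x^N,e^N)\to\Lambda(x,e)$, where $e^N_{lm}=\xi_l^N\xi_m^{N*}$. In the GNS space of the limiting trace, $e$ acts as zero. So Lemma 3.1 compares $(x^N,e^N,G^N)$ with $(\tilde x,e,s)$, where $e$ is extended by zero.

For every polynomial $Q$, the operator
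$$e_{1l}Q(\tilde x,s)e_{m1}-\langle\xi_l,Q(\tilde x,s)\xi_m\rangle e_{11}$$
vanishes. Lemma 3.1 therefore gives
$$\langle\xi_l^N,Q(x^N,G^N)\xi_m^N\rangle\to\langle\xi_l,Q(\tilde x,s)\xi_m\rangle.$$
Define $\zeta_i^N$ and $\eta_i^N$ by the matrix version of (3.4). Testing $X^N$ on the span of the $\zeta_i^N$ gives $\liminf\lambda_k(X^N)\ge\lambda_k(X)-\varepsilon$.

Finally, $X-\sum_i\eta_i\eta_i^*$ is a matrix polynomial in $(\tilde x,e,s)$. Interlacing and Lemma 3.1 give
$$\limsup\lambda_k(X^N)\le\limsup\lambda_1\Big(X^N-\sum_i\eta_i^N\eta_i^{N*}\Big)\le\lambda_k(X)+\varepsilon.\qquad∎$$

**Corollary 3.3.** *Let $x^N$ be uniformly bounded deterministic matrices, and let $y_N$ be matricial pairs with $\mathrm d(x^N,y_N)\to0$. Then $\mathrm d((x^N,G^N),\Gamma y_N)\to0$ in probability.*

*Proof.* By compactness, we may assume that $x^N$ and $y_N$ converge to a matricial pair $x$. By Proposition 3.2, we can choose deterministic matrices $z_N$ of strictly increasing sizes such that
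$$\mathrm d(z_N,y_N)\le1/N,\qquad\mathbb P\big[\mathrm d((z_N,G),\Gamma y_N)\le1/N\big]\ge1/2,$$
where $G$ is a Gaussian tuple of the size of $z_N$. Since $z_N\to x$, the same proposition gives $(z_N,G)\to\Gamma x$ in probability. This forces $\Gamma y_N\to\Gamma x$. Also $(x^N,G^N)\to\Gamma x$ in probability. ∎

## 4. Proofs of Theorem A and Corollary B

### 4.1 Matrix histories and free histories

Return to the notation of Section 1.3. Let $\mathcal G(\mathfrak h)$ be the space (1.1) with $(\mathcal H,a)$ replaced by $(L^2(\tau),a^\tau)$. With cyclic vector $\hat1$, this is the GNS space of the free product of $\tau$ and the semicircular family $(s(w))_{w\in\mathfrak h}$ [Sh].

Suppose $\mathfrak h=\mathfrak h'\oplus\mathfrak h''$. Cutting each elementary tensor after every factor that comes from $\mathfrak h''$ gives
$$\mathcal F(\mathfrak h)=\bigoplus_{p\ge0}\big(\mathfrak h''\otimes\mathcal G(\mathfrak h')\big)^{\otimes p}\otimes\mathcal F(\mathfrak h'). \tag{4.1}$$
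On the summands $p\ge1$, the operators $\tilde a$ and $s(w')$, for $w'\in\mathfrak h'$, act on the first factor $\mathcal G(\mathfrak h')$. For $w''\in\mathfrak h''$, the operator $\ell(w'')$ creates the factor $w''\otimes\hat1$. Thus construction (1.1) can be performed in stages.

Fix integers $n,r\ge1$. Let $\mathfrak h_k$ consist of the $\mathbb R^d$-valued functions supported in $[0,k/n]$ that are constant on each interval of the grid of mesh $1/n$. Put
$$\mathcal H_k=\mathcal F(\mathfrak h_k)\subset\mathcal F_{k/n},\qquad s_j^{(k)}=s\big(\sqrt n\,1_{((k-1)/n,\,k/n]}\,e_j\big).$$
A **free history** of length $k$ is a tuple
$$y_k=\big(\tilde a,K_0,s^{(1)},K_1,\dots,K_{k-1},s^{(k)}\big)\big|_{\mathcal H_k},\qquad K_l\in\mathcal K_r(\mathcal H_l),$$
where each $K_l$ is extended by zero. Its trace is the free product trace, with every $K_l$ set to zero. Let $\mathcal R_k$ be the set of free histories of length $k$. It is bounded in norm. By (4.1),
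$$y_{k+1}=\Gamma(y_k,K_k). \tag{4.2}$$

Realize $G^N$ as the time-one value of a Brownian motion on $d$-tuples of self-adjoint matrices. Let $G^{(k)}$ be $\sqrt n$ times its $k$-th increment on the grid. A **matrix history** is a tuple
$$Y_k^N=\big(A^N,K_0^N,G^{(1)},\dots,K_{k-1}^N,G^{(k)}\big),$$
where $K_l^N\in\mathcal K_r(\mathbb K^N)$ is measurable with respect to the Brownian motion up to time $l/n$.

**Proposition 4.1.**

1. *Every free history $y_k$ is a limit in probability of matrix histories $Y_k^N$.*
2. *Every sequence of matrix histories satisfies $\mathrm d(Y_k^N,\mathcal R_k)\to0$ in probability.*

*Proof.* Both statements hold for $k=0$ by (H), and we argue by induction. Matrices of bounded rank and norm change normalized traces by $O(1/N)$, so Lemma 2.2 applies to our pairs. To apply results about deterministic sequences, we pass to almost surely convergent subsequences and condition on the past at time $k/n$. This past is independent of $G^{(k+1)}$.

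For (1), suppose $Y_k^N\to y_k$ in probability. By Lemma 2.2,
$$\inf_{K'\in\mathcal K_r(\mathbb K^N)}\mathrm d\big((Y_k^N,K'),(y_k,K_k)\big)\to0\quad\text{in probability}.$$
Let $K_k^N$ be the first element of a fixed dense sequence that achieves this infimum within $1/N$. This choice is measurable. Proposition 3.2 and (4.2) give $Y_{k+1}^N\to y_{k+1}$. The argument also shows that all pairs $y_k$ and $(y_k,K_k)$ are matricial.

For (2), the induction hypothesis and Lemma 2.2 show that the distance from $(Y_k^N,K_k^N)$ to the set
$$\{(y_k,K):y_k\in\mathcal R_k,\ K\in\mathcal K_r(\mathcal H_k)\}$$
tends to zero in probability. Apply Corollary 3.3 and (4.2). ∎

### 4.2 Step controls

A free history $y_n$ defines a **step control**, given by $\kappa_t=nK_k$ for $k/n<t\le(k+1)/n$. By (4.1), the same operators act on $\mathcal F_1\ominus\mathcal H_n$ as a multiple of the GNS tuple of $y_n$. This summand is absorbed, by (3.1). Therefore
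$$\Phi(\kappa)=\Lambda\Big(\big(\tilde a,\ n^{-1/2}\textstyle\sum_ks^{(k)}+\sum_kK_k\big)\big|_{\mathcal H_n}\Big),\qquad\mathcal E(\kappa)=\dfrac{\beta n}4\sum_k\|K_k\|_2^2. \tag{4.3}$$

For any square-integrable drift $\kappa$, on matrices or on $\mathcal F_1$, put $D_k=\int_{(k-1)/n}^{k/n}\kappa_t\,dt$. Cauchy–Schwarz gives
$$n\sum_{k=1}^{n-1}\|D_k\|_2^2\le\int_0^1\|\kappa_t\|_2^2\,dt,\qquad\Big\|\int_0^1\kappa_t\,dt-\sum_{k=1}^{n-1}D_k\Big\|_2^2\le\frac1n\int_0^1\|\kappa_t\|_2^2\,dt. \tag{4.4}$$
The increment $D_k$ is available at time $k/n$, so it can be applied during the next interval.

**Lemma 4.2.** *For every control $\kappa$ and every $\delta>0$, there is a step control $\kappa'$, for some $n$ and $r$, with $\mathcal E(\kappa')\le\mathcal E(\kappa)$ and $\|\int\kappa-\int\kappa'\|\le\delta$.*

*Proof.* Take $n$ large and use the drift $nD_k$ on $(k/n,(k+1)/n]$ for $1\le k<n$, and zero on the first interval. By (4.4), this does not increase the energy and changes the integral arbitrarily little.

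The operator $D_k$ is supported on $\mathcal F_{k/n}$. Under dyadic refinement of the grid, the spaces of type $\mathcal H_l$ associated with time $k/n$ increase to a dense subspace of $\mathcal F_{k/n}$. Compress each $D_k$ to a sufficiently large finite-dimensional subspace of such a space. This gives the required step control on a finer grid. ∎

### 4.3 Proof of Theorem A

The function $I$ is lower semicontinuous. Since $\|\int\kappa\|^2\le4\mathcal E(\kappa)/\beta$, its level sets are bounded in norm, hence compact. The Laplace principle with a good rate function is equivalent to the LDP [DE, Theorem 1.2.3]. So it suffices to show, for bounded continuous $f$, that
$$v_N:=-\frac1N\log\mathbb E\,e^{-Nf(A^N,G^N)}\ \longrightarrow\ v:=\inf_\kappa\{f(\Phi(\kappa))+\mathcal E(\kappa)\}=\inf(f+I).$$

The Boué–Dupuis formula [BD] states that, for a standard Brownian motion $W$ in a Euclidean space and a bounded measurable function $F$,
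$$-\log\mathbb E\,e^{-F(W_1)}=\inf_u\mathbb E\Big[F\Big(W_1+\int_0^1u_t\,dt\Big)+\frac12\int_0^1|u_t|^2dt\Big].$$
The infimum is over square-integrable progressively measurable $u$. In the Hilbert–Schmidt inner product, $G^N=\sqrt{2/(\beta N)}\,W_1$. Hence
$$v_N=\inf_{\kappa^N}\mathbb E\Big[f\Big(A^N,G^N+\int_0^1\kappa_t^N\,dt\Big)+\frac\beta4\int_0^1\|\kappa_t^N\|_2^2\,dt\Big]. \tag{4.5}$$

For a matrix history of length $n$, define
$$c(Y_n^N)=f\Big(A^N,\ n^{-1/2}\sum_kG^{(k)}+\sum_kK_k^N\Big)+\frac{\beta n}4\sum_k\|K_k^N\|_2^2,$$
and define $c$ on free histories in the same way. A self-adjoint operator $K$ of rank at most $r$, in dimension at least $r$, satisfies $\|K\|_2^2=\sum_{i\le r}\lambda_i(K^2)$. So $c$ is a continuous function of the type of the history, and it is bounded on histories. By (4.3), $c(y_n)=f(\Phi(\kappa))+\mathcal E(\kappa)$ for the associated step control.

**Upper bound on $v_N$.** Given $y_n$, take the matrix histories of Proposition 4.1(1). Use the drift $nK_k^N$ on $(k/n,(k+1)/n]$ in (4.5). This gives $\limsup v_N\le c(y_n)$. By Lemma 4.2 and (2.2), $\limsup v_N\le v$.

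**Lower bound on $v_N$.** Let $\kappa^N$ be optimal in (4.5) within $1/N$. Then $\mathbb E\int\|\kappa_t^N\|_2^2\,dt\le C$, where $C$ depends only on $\|f\|_\infty$. Fix $M,\varepsilon>0$. The event
$$\Omega_N=\Big\{\int_0^1\|\kappa_t^N\|_2^2\,dt\le M,\ \ \|G^N\|\le3\Big\}$$
has probability at least $1-C/M-o(1)$. Choose $\delta\le1$ from (2.2), with $R=\sup_N\|A^N\|+4+\sqrt M$. Then choose $n$ with $\sqrt{M/n}\le\delta/2$.

Form the increments $D_k$ of $\kappa^N$, and put $K_0^N=0$. For $1\le k<n$, put $K_k^N=0$ if $\|D_k\|_2^2>M$. Otherwise, obtain $K_k^N$ from $D_k$ by setting to zero all eigenvalues of modulus at most $\delta/(2n)$. This defines a matrix history, with $r$ depending only on $M,n,\delta$.

We always have $\|K_k^N\|_2\le\|D_k\|_2$. On $\Omega_N$, (4.4) gives $\|\int\kappa^N-\sum_kK_k^N\|\le\delta$. Hence, by (2.2) and (4.4),
$$v_N+\frac1N\ge\mathbb E\,c(Y_n^N)-\varepsilon-2\|f\|_\infty\,\mathbb P(\Omega_N^c).$$
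The set $\mathcal R_n$ is relatively compact, and $c\ge v$ on it. Proposition 4.1(2) therefore gives $\liminf\mathbb E\,c(Y_n^N)\ge v$. Letting $M\to\infty$ and $\varepsilon\to0$ gives $\liminf v_N\ge v$.

Finally, for continuous $F$ the contraction principle gives a good rate function $I_F$. For open $O$,
$$\inf_OI_F=\inf_{F^{-1}(O)}I=\inf\{\mathcal E(\kappa):F(\Phi(\kappa))\in O\}.$$
A lower semicontinuous function is determined by its infima over open sets. This gives the stated formula. ∎

### 4.4 Proof of Corollary B

We use the coupling of Collins and Male [CM]. Let $F_{\rm sc}$ be the distribution function of the semicircle law, and put
$$\mathrm u(x)=\exp\big(i\pi(2F_{\rm sc}(x)-1)\big).$$

Let $\beta=2$. Couple a Haar unitary $U$ and a new GUE matrix $G'$ by giving them the same Haar eigenbasis. List the eigenangles $\phi_j\in(-\pi,\pi]$ of $U$ and the eigenvalues $x_j$ of $G'$ in increasing order.

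Both empirical measures concentrate at speed $N^2$ [AGZ, §4.4; MM]. So, outside an event of probability at most $e^{-c(\varepsilon)N^2}$ for large $N$, both $\phi_j$ and $\pi(2F_{\rm sc}(x_j)-1)$ are within $\varepsilon$ of $-\pi+2\pi j/N$ for all $j$. In that case $\|U-\mathrm u(G')\|\le2\varepsilon$. Do this independently for each Haar matrix.

We also have the standard bound
$$\mathbb P(\|G^N\|>M)\le e^{-cM^2N}\qquad(M\text{ large}). \tag{4.6}$$
Hence $\Lambda(A^N,G^N,U^N)$ and $\Lambda(A^N,G^N,\mathrm u(G'))$ are exponentially equivalent at speed $N$. By polynomial approximation of $\mathrm u$, the latter is a continuous function of $\Lambda(A^N,G^N,G')$. Theorem A and [DZ, Theorem 4.2.13] give the LDP. Its rate function is (1.2), with $\mathrm u$ applied to the additional coordinates of $s+\int\kappa$.

Let $\beta=1$. Apply Theorem A in dimension $2N$, with deterministic matrices $A^N\otimes I_2$ and $I_N\otimes e_{12}$. A diagonal block of a GOE matrix of size $2N$, multiplied by $\sqrt2$, is a GOE matrix of size $N$. An off-diagonal block $C$ gives an antisymmetric Gaussian matrix $R=C-C^{\mathsf T}$, with off-diagonal entries of variance $1/N$.

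The type of these $N\times N$ matrices is a continuous function of the type in dimension $2N$. Indeed, a matrix polynomial in them, extended by a large negative constant on the other block, is a matrix polynomial in the original variables.

The spectral measure of $iR$ concentrates at the semicircle law, and $\mathrm u(iR)\in SO(N)$. Both $R$ and a Haar element of $SO(N)$ are invariant under conjugation by $O(N)$. Couple their normal forms, which consist of $2\times2$ blocks, in a common Haar basis, and conclude as before. ∎

## 5. Proof of Theorem C

Until Section 5.4, assume $\sup_N\|B_N\|<\infty$. Every subsequence has a further subsequence satisfying (H). So it suffices to assume (H), with $A^N=B_N$ and $d=1$, and to show that the rate function given by Theorem A equals $\mathcal J$. By Lemma 4.2, only step controls need to be considered.

### 5.1 The eigenvalues decouple

Let $\nu_t$ be the free convolution of $\nu$ with the semicircle law of variance $t$. Let $\rho_t$ be its right edge, and put $g_t(x)=\int(x-b)^{-1}d\nu_t(b)$.

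Put $H_t(u)=u+tg(u)$ for $u\ge\rho_0$, with $H_0(u)=u$. This function is convex. Let $u_t$ be its minimizer. Since $-g'$ is continuous and strictly decreasing, $t\mapsto u_t$ is continuous and nondecreasing, with $u_0=\rho_0$. Biane's theorem [Bi] gives
$$\rho_t=H_t(u_t),\qquad g_t(H_t(u))=g(u)\quad(u>u_t). \tag{5.1}$$
The map $H_t:[u_t,\infty)\to[\rho_t,\infty)$ is an increasing $1$-Lipschitz bijection. Let $\omega_t$ be its inverse.

Throughout this section, $h=1/n$ and $t=kh$. Define
$$T_k(y)=H_{t+h}\big(\omega_t(y\vee\rho_t)\vee u_{t+h}\big).$$
This map is nondecreasing and $1$-Lipschitz, because $0\le H_{t+h}'\le H_t'$ on $(u_{t+h},\infty)$. It sends $\rho_t$ to $\rho_{t+h}$.

For a step control, put
$$X_k=\Big(\tilde a+\sqrt h\sum_{l\le k}s^{(l)}+\sum_{l<k}K_l\Big)\Big|_{\mathcal H_k}.$$
Then $\lambda_i(X_0)=\theta_i$. By (4.3), the outcome of the control is $(\lambda_i(X_n))_i$. The next lemma is the Fock space form of the outlier formula of [CDFF].

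**Lemma 5.1.** *For all $k$ and $i$, we have $\lambda_\infty(X_k)=\rho_t$ and $\lambda_i(X_{k+1})=T_k(\lambda_i(X_k+K_k))$.*

*Proof.* The first claim holds for $k=0$. Assume it for $k$, and put $X=X_k+K_k$. Then $\lambda_i(X)\ge\lambda_\infty(X)=\rho_t$.

By (4.2), $\mathcal H_{k+1}=\mathcal H_k\oplus(\mathcal G\otimes\mathcal H_k)$, where $\mathcal G=\bigoplus_{p\ge1}\mathcal G(\mathfrak h_k)^{\otimes p}$ is the GNS space of the trace at step $k+1$. In this decomposition,
$$X_{k+1}=\begin{pmatrix}X&\sqrt h\,\hat1^*\otimes1\\ \sqrt h\,\hat1\otimes1&Z\otimes1\end{pmatrix}.$$
Here $Z$ has spectral measure $\nu_{t+h}$ at $\hat1$, and its spectrum is $\operatorname{supp}\nu_{t+h}$. The lower block shows that $\lambda_i(X_{k+1})\ge\rho_{t+h}$.

For $c>\rho_{t+h}$, the operator $Z-c$ is negative and invertible. Taking its Schur complement gives
$$\lambda_i(X_{k+1})>c\iff\lambda_i(X)>c-hg_{t+h}(c).$$
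Write $c=H_{t+h}(u)$ with $u>u_{t+h}$. By (5.1), $c-hg_{t+h}(c)=H_t(u)$. So $\lambda_i(X_{k+1})>H_{t+h}(u)$ if and only if $\omega_t(\lambda_i(X))>u$. This is the second claim. Letting $i\to\infty$ gives the first claim for $k+1$. ∎

### 5.2 One particle

A *particle* starts at $x_0=\theta\ge\rho_0$ and moves by $x_{k+1}=T_k(x_k+\Delta_k)$. We call the real numbers $\Delta_k$ its *kicks*. Its *cost* is $\frac{\beta n}4\sum_{k<n}\Delta_k^2$.

**Lemma 5.2.**

1. *Every particle has cost at least $J(\theta,x_n)$.*
2. *For $x\ge\rho_1$, one can choose kicks for each $n$ such that $x_n\to x$ and the cost is at most $J(\theta,x)+o(1)$.*

*Proof.* In part (1), let $x=x_n$. In both parts, put $\omega=\omega(x)=\omega_1(x)$ and $\gamma=\theta\vee\omega^*(x)$. Let $\mathcal I$ be the closed interval with endpoints $\gamma$ and $\omega$. Its left endpoint $m$ satisfies $H(m)\le x$, so $g$ is bounded on $[m,\infty)$.

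**Part (1).** For $t>0$ and $z\in\mathcal I$, define
$$\psi_t(z)=\frac2t\int_\gamma^z\big(H_t(z)-H_t(u)\big)du=\frac{(z-\gamma)^2}t+2\int_\gamma^z\big(g(z)-g(u)\big)du.$$
Then $\psi_t'(z)=\frac2t(z-\gamma)H_t'(z)$, and $J(\theta,x)=\frac\beta4\psi_1(\omega)$ by (1.4).

Put $z_k=\omega_t(x_k)$ and $z_k'=\omega_t((x_k+\Delta_k)\vee\rho_t)$. These points satisfy
$$z_k,z_k'\ge u_t,\qquad z_{k+1}=z_k'\vee u_{t+h},\qquad|H_t(z_k')-H_t(z_k)|\le|\Delta_k|.$$
Replace each $z_k$ and $z_k'$ by the nearest point of $\mathcal I$. Since $\max\mathcal I\ge u_1$, the three relations persist. Now $z_0=\gamma$ and $z_n=\omega$. With the convention $\psi_0(z_0)=0$, we claim that
$$\psi_{t+h}(z_{k+1})\le\psi_{t+h}(z_k')\le\psi_t(z_k)+\Delta_k^2/h. \tag{5.2}$$
Summing (5.2) over $k$ proves (1).

The first inequality needs proof only if $z_k'<u_{t+h}$. In that case $m<\omega$, so $\gamma=m\le z_k'$. Hence $\psi_{t+h}'\le0$ on $(z_k',u_{t+h})$, as required.

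For $k=0$, the second inequality follows from $\psi_h(z)\le(z-\gamma)^2/h$, which holds because $g$ decreases. For $k\ge1$, put $q=z_k'-\gamma$ and $D=H_t(z_k')-H_t(z_k)$. Since $H_t$ is increasing and $1$-Lipschitz between $z_k$ and $z_k'$,
$$\psi_t(z_k')-\psi_t(z_k)=\frac2t\Big(qD-\int_{z_k}^{z_k'}(z_k'-u)\,dH_t(u)\Big)\le\frac{2qD-D^2}t.$$
Therefore, by Cauchy–Schwarz,
$$\psi_{t+h}(z_k')-\psi_t(z_k)\le\frac{q^2}{t+h}-\frac{(q-D)^2}t\le\frac{D^2}h\le\frac{\Delta_k^2}h.$$

**Part (2).** First start the particle at $\gamma$ instead of $\theta$, and let it follow the line $x_k=\gamma+t(x-\gamma)$. We have
$$x_k\ge(1-t)m+tH(m)=H_t(m)\ge\rho_t.$$
So $z_k=\omega_t(x_k)$ is defined, and $z_k\ge m$. For $k\ge1$, put
$$p_k=\frac{z_k-\gamma}t=x-\gamma-g(z_k).$$
These numbers are bounded uniformly in $k$ and $n$. The kicks $\Delta_k=H_t(z_{k+1})-x_k=hp_{k+1}$ produce this trajectory.

To bound the cost, let
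$$\chi_t(z)=2\int_\gamma^z\big(x-\gamma-g(u)\big)du-\frac{(z-\gamma)^2}t.$$
Its derivative is $\frac2t(x_k-H_t(z))$. By convexity of $H_t$, the point $z_k$ maximizes $\chi_t$ on $[m,\infty)$. Hence $\chi_h(z_1)\ge\chi_h(\gamma)=0$, and for $1\le k<n$,
$$\chi_{t+h}(z_{k+1})-\chi_t(z_k)\ge\chi_{t+h}(z_k)-\chi_t(z_k)=\frac k{k+1}\,hp_k^2.$$
Summing gives
$$n\sum_k\Delta_k^2=h\sum_{k=1}^np_k^2\le\chi_1(\omega)+O\Big(\frac{\log n}n\Big)=\frac4\beta J(\theta,x)+o(1).$$
This proves (2) when $\theta=\gamma$.

If $\theta<\gamma$, then $\gamma=\omega^*(x)>\rho_0$. So $H(\gamma)=x$, $\gamma\le u_1$, and $x_k=H_t(\gamma)$. Let $t_0$ be the last grid time with $u_{t_0}\le\gamma$. All kicks before time $t_0$ vanish, and $u_{t_0}\to\gamma$ as $n\to\infty$.

Apply the same kicks to the particle started at $\theta$. At time $t_0$ it is at $H_{t_0}(\theta\vee u_{t_0})$, which is within $\gamma-u_{t_0}=o(1)$ of $H_{t_0}(\gamma)$. The maps $T_k$ are $1$-Lipschitz, so it ends within $o(1)$ of $x$. ∎

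### 5.3 All eigenvalues

**The rate is at least $\mathcal J$.** Consider a step control. By Lemma 5.1, for each $i$ the sequence $(\lambda_i(X_k))_k$ is a particle started at $\theta_i$, with kicks
$$\Delta_{k,i}=\lambda_i(X_k+K_k)-\lambda_i(X_k).$$
The Hoffman–Wielandt inequality, applied to increasing finite-dimensional compressions, gives $\sum_i\Delta_{k,i}^2\le\|K_k\|_2^2$. By Lemma 5.2(1),
$$\mathcal E(\kappa)\ge\sum_iJ(\theta_i,\lambda_i(X_n)).$$
By (1.3), each $J(\theta_i,\cdot)$ is continuous and nonnegative, so $\mathcal J$ is lower semicontinuous. Hence the rate function is at least $\mathcal J$.

**The rate is at most $\mathcal J$.** Let $\mathcal J(x)<\infty$, and fix an integer $q$. For $i\le q$, steer a particle from $\theta_i$ towards $x_i$ as in Lemma 5.2(2), with kicks $\Delta_{k,i}$. Let $\xi^k$ list the positions of these $q$ particles at step $k$ in decreasing order, followed by $\rho_t,\rho_t,\dots$ We construct a step control such that
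$$\|K_k\|_2^2=\sum_{i\le q}\Delta_{k,i}^2,\qquad\sup_i|\lambda_i(X_k)-\xi_i^k|\le\varepsilon_k:=\theta_{q+1}-\rho_0+\frac k{n^2}. \tag{5.3}$$

The second bound holds for $k=0$. Suppose it holds for $k$. By functional calculus, move the spectrum of $X_k$ in $[\rho_t-n^{-2},\rho_t]$ to the point $\rho_t$. Since $\lambda_\infty(X_k)=\rho_t$, the resulting operator has orthonormal eigenvectors $v_j$ with eigenvalues $\lambda_j(X_k)$, for all $j\ge1$. On their orthogonal complement it is at most $\rho_t$.

Let $\delta_j$ be the kick of the particle in position $j$, with $\delta_j=0$ for $j>q$. Put
$$K_k=\sum_{j\le q}\delta_jv_jv_j^*.$$
Then $\lambda_i(X_k+K_k)$ is within $\varepsilon_k+n^{-2}$ of $\lambda_i(\operatorname{diag}(\xi_j^k+\delta_j))$. The latter is the $i$-th largest of the numbers $(\xi_j^k+\delta_j)\vee\rho_t$. Applying the nondecreasing $1$-Lipschitz map $T_k$ gives (5.3) for $k+1$.

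Let $n\to\infty$ and then $q\to\infty$. The outcomes converge to $x$ in $\mathbb R^{\mathbb N}$, and the upper limit of the energies is at most $\mathcal J(x)$. This proves Theorem C for bounded $B_N$.

### 5.4 Matrices that are not bounded below

Let $B_N^R=B_N\vee(-R)$, and mark the associated objects with a superscript $R$. Write $G=G_1^N$. Let $C$ be the compression of $B_N+G$ to the spectral subspace $\{B_N>-R\}$. On the event $\|G\|\le M$, for every $\varepsilon>0$,
$$B_N+G\le B_N^R+G\le(C+\varepsilon)\oplus(-R+M+M^2/\varepsilon).$$
Also, for fixed $i$ and large $R$ and $N$, we have $\lambda_i(B_N+G)\ge\lambda_i(C)\ge\rho_0-1-M$. So, for $R$ large in terms of $M$ and $\varepsilon$,
$$0\le\lambda_i(B_N^R+G)-\lambda_i(B_N+G)\le\varepsilon.$$

By (4.6), the truncated eigenvalue sequences are exponentially good approximations in $\mathbb R^{\mathbb N}$, and the original sequence is exponentially tight. By [DZ, Theorem 4.2.16], it satisfies an LDP with good rate function
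$$\sup_{O\ni x\text{ open}}\ \liminf_{R\to\infty}\ \inf_O\mathcal J^R. \tag{5.4}$$

We have $0\le g^R-g\le(R+\rho_0)^{-1}$ on $(\rho_0,\infty)$. So $T^R\to T$ uniformly, and $J^R(\theta,\cdot)\to J(\theta,\cdot)$ locally uniformly by (1.3). Fatou's lemma shows that (5.4) is at least $\mathcal J(x)$.

Conversely, suppose $\mathcal J(x)<\infty$. Define
$$x_i^R=x_i\vee T^R(\theta_{q+1})\quad(i\le q),\qquad x_i^R=T^R(\theta_i)\quad(i>q).$$
This sequence is nonincreasing and bounded below by $\rho_1^R$. It lies in any given neighbourhood of $x$ once $q$ and $R$ are large. By (1.3), $J^R(\theta,\cdot)$ vanishes at $T^R(\theta)$ and is nonincreasing to its left. Hence
$$\limsup_{R\to\infty}\mathcal J^R(x^R)\le\lim_{R\to\infty}\sum_{i\le q}J^R(\theta_i,x_i)\le\mathcal J(x).$$
So (5.4) equals $\mathcal J(x)$. This completes the proof of Theorem C. ∎
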